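\documentclass{amsart}
\usepackage[margin={100pt,100pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bC}{\boldsymbol{C}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\graph}{\operatorname{graph}}
\newcommand{\Sing}{\operatorname{Sing}}
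\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regularity and Compactness for Stable Free Boundary Integral Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an integral $n$-varifold in a Riemannian $(n+1)$-manifold with boundary. We assume that $V$ is stationary in the free boundary sense and has stable regular part. Nothing is assumed about the size of the singular set or the curvature of the boundary, and $V$ may have mass on the boundary. We show that if $V$ has no classical singularity, in the interior or on the boundary, then it is regular outside a closed set of dimension at most $n-7$. The condition is also necessary, and the varifolds that satisfy it form a compact class under mass bounds. This is the free boundary counterpart of Wickramasekera's theorem, and it answers a question of Bellettini, Li, Parise and Sarnataro.
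\end{abstract}

\maketitle

\section{Introduction}

A soap film whose edge can slide along the wall of a container is modelled by a free boundary minimal hypersurface. Let $(N,g)$ be a smooth Riemannian manifold with boundary, of dimension $n+1\ge 3$. A smooth hypersurface $\Sigma$ that meets $\partial N$ exactly along $\partial\Sigma$ is critical for area, under deformations preserving $\partial N$, if and only if
\[
\begin{cases}
\boldsymbol{H}_\Sigma=0 & \text{on }\Sigma,\\
\Sigma\perp\partial N & \text{along }\partial\Sigma.
\end{cases}
\]
Variational methods usually give much less. They produce an integral varifold $V$ that is stationary under these deformations, and is stable on the part already known to be smooth. One would like to know what further information makes $V$ regular.

Without boundary, the answer is known. Schoen and Simon \cite{SS} proved that the singular set has dimension at most $n-7$ if it has locally finite $\Ha^{n-2}$ measure. Wickramasekera \cite{Wic} removed all assumptions on its size. He only excluded \emph{classical singularities}, where three or more $C^{1,\alpha}$ sheets meet along a common boundary.

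At a free boundary, Gr\"uter and Jost \cite{GJ1} proved the analogue of Allard's theorem. The Schoen--Simon theory was adapted to convex containers by Gr\"uter--Jost \cite{GJ2} and De Lellis--Ramic \cite{DR}, and Guang, Li and Zhou \cite{GLZ} obtained curvature estimates in low dimensions. For capillary hypersurfaces in a half-space, see Wang and Zhang \cite{WZ}. The closest result to ours is due to Bellettini, Li, Parise and Sarnataro \cite{BLPS}. They proved the free boundary Schoen--Simon theorem in every container and every dimension, for hypersurfaces whose singular set has locally finite $\Ha^{n-2}$ measure. In \cite[Section 1]{BLPS} they ask which structural hypothesis gives an optimal theory without this bound. Work on that problem is announced in \cite{LPS}, with the additional hypothesis that $V$ is stationary across the set where it touches $\partial N$.

This paper answers their question, and does not need the additional hypothesis. We first describe the terms; the precise definitions are in Section \ref{sec:main}. A point of $\spt\|V\|\cap\partial N$ is \emph{regular} in two situations. Either $V$ is locally a multiple of a smooth hypersurface that meets $\partial N$ orthogonally, or $V$ is locally a sum of ordered $C^{1,1}$ graphs over $\partial N$ that are minimal where they do not touch $\partial N$. A point is a \emph{boundary classical singularity} if $V$ is locally a sum of $C^{1,\alpha}$ sheets with a common boundary in $\partial N$, and the sheets are neither all orthogonal nor all tangent to $\partial N$ at that point.

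\begin{theorem}\label{thm:reg}
Let $V$ be an integral $n$-varifold in $N$ that is stationary in the free boundary sense and has stable regular part. Suppose that $V$ has no interior or boundary classical singularity. Then $\Sing V$ is empty if $n\le 6$, is discrete if $n=7$, and has Hausdorff dimension at most $n-7$ if $n\ge 8$.
\end{theorem}

The hypothesis cannot be weakened, as the first part of the next corollary shows.

\begin{corollary}\label{cor:equiv}
Let $V$ be an integral $n$-varifold in $N$ that is stationary in the free boundary sense and has stable regular part. The following are equivalent:
\begin{enumerate}[\normalfont(a)]
\item $V$ has no interior or boundary classical singularity;
\item $\Ha^{n-1}(\Sing V)=0$;
\item the conclusion of Theorem \ref{thm:reg} holds.
\end{enumerate}
If $\|V\|$ vanishes on the part of $\partial N$ where the mean curvature of $\partial N$ is nonzero, then near each regular point $V$ is a multiple of a smooth embedded minimal hypersurface.
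\end{corollary}

\begin{theorem}\label{thm:cpt}
Every sequence of varifolds that satisfy the hypotheses of Theorem \ref{thm:reg} and have locally bounded mass has a subsequence converging to a varifold that satisfies the same hypotheses. The convergence is graphical away from the singular set of the limit.
\end{theorem}

Our proof shares some features with that of G. Wang \cite{Wang}. To study a varifold with prescribed contact angle, he adds the wetted part of the wall with a suitable weight. After reflection, the contact line becomes the spine of a stationary junction. The curvature of the container is absorbed into an almost Euclidean metric, and regularity follows from excess decay at the junction, as in the work of Simon \cite{Sim93}. (A related theorem was proved by a viscosity method in \cite{DEGL}.) Like him, we work in an almost Euclidean metric and prove excess decay, here at junctions with any number of sheets, which we call \emph{books}. The sheets lying along the wall are analogous to the wetted region. The main step is to show that a stable varifold close to a singular book contains an actual junction.

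Two difficulties arise. First, the reflected metric is only Lipschitz, so \cite{Wic} does not apply to the double of $V$. We therefore reflect only blow-up limits, for which the wall is flat. An induction on the density, modelled on that of \cite{Wic}, shows that near a book $V$ is close to a union of flat pieces at every boundary point and every scale.

Second, the method of \cite{Sim93,Wang} needs points of high density all along the spine, and these are not available in advance. Instead we parametrize the sheets outside a thin unresolved core. We prove excess decay down to the width of the core, in the spirit of the large-scale estimates of Avellaneda and Lin \cite{AL}. Together with the flatness at all scales, this forces the core to be empty. The sheeting theorems then follow by short arguments. We do not use the sheeting theorems of \cite{BLPS}. Those also cover immersions, which we do not treat.

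In Section \ref{sec:main} we fix notation and state the main theorem precisely. Section \ref{sec:flat} sets up the induction and proves flatness at all scales. Section \ref{sec:param} constructs the parametrization near a singular book, and Section \ref{sec:excess} proves the excess decay and excludes such books. Sections \ref{sec:orth} and \ref{sec:tan} treat the limits that are orthogonal and tangential to the wall. The main results are proved in Section \ref{sec:proofs}. Appendix \ref{sec:app} records the standard facts that we use about free boundary varifolds.

\section{Main Theorem}\label{sec:main}

\subsection{Basic Notation}
We fix $n\ge 2$ and $\alpha\in(0,\frac12)$.
\begin{itemize}
\item Points of $\R^{n+1}$ are written $X=(x,y)$, with $x=(x_1,x_2)\in\R^2$ and $y\in\R^{n-1}$. We use $e_1,e_2$ for the first two basis vectors of both $\R^2$ and $\R^{n+1}$.
\item $\HH=\{x_1\ge0\}$, and $\partial\HH$ is the \emph{wall}. We put $\B_\rho(X)=B_\rho(X)\cap\HH$ and $\B_\rho=\B_\rho(0)$. The letter $Z$ denotes a point of the wall.
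\item Metrics on subsets of $\HH$ are smooth and in Fermi form: $g_{11}=1$ and $g_{1a}=0$ for $a\ge2$. Thus $e_1$ is the gradient of $x_1$. The Euclidean metric is $\delta$, and
\[
\mu(g)=\sum_{k\ge0}2^{-k}\min\{1,\|g-\delta\|_{C^k}\}.
\]
When $\mu(g)$ is small, $\|g-\delta\|_{C^3}\le 8\mu(g)$.
\item $V_{Z,\rho}$ is the image of a varifold $V$ under $X\mapsto(X-Z)/\rho$, and $g_{Z,\rho}(X)=g(Z+\rho X)$. For $\rho\le1$ we have $\mu(g_{Z,\rho})\le\mu(g)$.
\item $|M|$ is the multiplicity one varifold of $M$, and $\nabla$ is the gradient along a varifold.
\item $\tilde V$ is the sum of $V$ and its reflection across the wall.
\end{itemize}

\subsection{Measures and Varifolds}
We follow \cite{All,Sim83}. A varifold in $N$ is \emph{stationary in the free boundary sense} if its first variation vanishes on compactly supported vector fields tangent to $\partial N$. If this holds in $(\HH,\delta)$, then $\tilde V$ is stationary in $\R^{n+1}$.

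When we blow up at $Z$, we first make $g(Z)=\delta$ by a linear change of $(x_2,y)$. In these coordinates we set
\[
\Theta(V,Z)=\lim_{\rho\to0}\frac{2\|V\|(\B_\rho(Z))}{\omega_n\rho^n},
\]
where $\omega_n$ is the volume of the unit $n$-ball. For $g=\delta$ this is the density of $\tilde V$.

We put $\bd(V,V')=\sup|V(f)-V'(f)|$, where $f$ ranges over the $1$-Lipschitz functions on the Grassmann bundle of $\HH$ that vanish for $|X|\ge1$. Convergence in $\bd$ implies varifold convergence in $\B_1$, and it follows from varifold convergence in any larger ball.

An \emph{interior classical singularity} is a point near which $\spt\|V\|$ is a union of three or more embedded $C^{1,\alpha}$ hypersurfaces with boundary that meet only along a common $C^{1,\alpha}$ boundary through that point. We rely on the following two theorems.

\begin{theorem}[Wickramasekera \cite{Wic}]\label{thm:W}
Let $g_i\to g$ smoothly on an open subset of $\R^{n+1}$. Let $V_i$ be $g_i$-stationary integral $n$-varifolds with locally bounded mass, stable regular part and no classical singularity. Then a subsequence converges to a varifold $V$ with the same properties for $g$. The singular set of $V$ is empty if $n\le6$, discrete if $n=7$, and of dimension at most $n-7$ otherwise. Near each regular point of $V$ the convergence is smooth, possibly with multiplicity.
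\end{theorem}

See Sections 3 and 18 of \cite{Wic}. The manifold is fixed there, but the estimates of Section 18 involve the metric only through bounds on its derivatives, so they are uniform along a smoothly convergent sequence. We write $\cW$ for the class of varifolds in $(\R^{n+1},\delta)$ with the properties in Theorem \ref{thm:W}.

\begin{theorem}[Gr\"uter--Jost \cite{GJ1}]\label{thm:GJ}
Let $V_i$ be integral and stationary in the free boundary sense in $(\B_{1/2},g_i)$, with $\mu(g_i)\to0$. Suppose that $V_i\to|H|$, where $H=\HH\cap\{x_2=0\}$. Then for large $i$, $V_i$ coincides in $\B_{1/4}$ with the graph over $H$ of a function that is smooth up to the wall, and these functions tend to zero smoothly.
\end{theorem}

For Riemannian metrics see \cite{EL} and \cite[Section 7]{Wang}. The higher derivatives are controlled by Schauder estimates.

\subsection{Main Results}

\begin{definition}\label{def:reg}
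A point of $\spt\|V\|$ is \emph{regular} if it is of one of three kinds.
\begin{enumerate}[(a)]
\item It lies in $N\setminus\partial N$, and $\spt\|V\|$ is a smooth embedded hypersurface nearby.
\item (\emph{Orthogonal point.}) It lies in $\partial N$, and nearby $V$ is an integer multiple of a smooth embedded hypersurface that meets $\partial N$ orthogonally along its boundary.
\item (\emph{Tangential point.}) It lies in $\partial N$, and nearby $V=\sum_{l=1}^m|\{x_1=u_l\}|$ in Fermi coordinates. Here $0\le u_1\le\dots\le u_m$ are $C^{1,1}$ functions on a ball in the wall, and the graph of $u_l$ is smooth and minimal where $u_l>0$.
\end{enumerate}
We write $\Reg^*V$ for the set of points of the first two kinds, and $\Sing V$ for the set of points of $\spt\|V\|$ that are not regular.
\end{definition}

\begin{remark}\label{rmk:graph}
In (c), $Du_l$ and $D^2u_l$ vanish a.e.\ on $\{u_l=0\}$. So the mean curvature vector of the graph is zero off the wall, and equals that of the wall a.e.\ on the wall. In particular, each graph is stationary in the free boundary sense.
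\end{remark}

\begin{definition}\label{def:classical}
A point $Z\in\partial N$ is a \emph{boundary classical singularity} of $V$ if the following holds near $Z$. We have $V=\sum_{j=1}^q|M_j|$, where the $M_j\subset N$ are embedded $C^{1,\alpha}$ hypersurfaces with a common $C^{1,\alpha}$ boundary $\Gamma$, and $Z\in\Gamma\subset\partial N$. The support of $V$ is smooth off $\partial N$. Finally, the tangent half-spaces of the $M_j$ at $Z$ are neither all orthogonal to $\partial N$ nor all tangent to $\partial N$.
\end{definition}

\begin{definition}
$\cS(N,g)$ is the class of integral $n$-varifolds $V$ in $N$ with the following properties.
\begin{enumerate}[(S1)]
\item $V$ is stationary in the free boundary sense.
\item For every $C^1$ normal vector field $\psi$ with compact support in $\Reg^*V$,
\[
\int\Big(|\nabla^\perp\psi|^2-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)|\psi|^2\Big)d\|V\|\ \ge\ \int_{\partial N\cap\Reg^*V}\mathrm{II}_{\partial N}(\psi,\psi)\,\vartheta\,d\Ha^{n-1}.
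\]
Here $\nu$ is a local unit normal, $\vartheta$ is the multiplicity, and $\mathrm{II}_{\partial N}\ge0$ for convex $N$.
\item $V$ has no interior or boundary classical singularity.
\end{enumerate}
\end{definition}

Condition (S2) is what we mean by a stable regular part. No stability is required at tangential points.

\begin{theorem}\label{thm:main}
Let $g_i\to g$ smoothly on $N$, and let $V_i\in\cS(N,g_i)$ have locally bounded mass. Then a subsequence converges to some $V\in\cS(N,g)$, and $\Sing V$ is as in Theorem \ref{thm:reg}. Near each point of $\Reg^*V$ the convergence is smooth up to the boundary, possibly with multiplicity. Near each tangential point of $V$, and for large $i$, $V_i$ is a sum of graphs as in Definition \ref{def:reg}(c). These graphs are bounded in $C^{1,1}$ and converge in $C^{1,\gamma}$ for every $\gamma<1$.
\end{theorem}

\begin{example}
Each part of the statement is sharp.
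\begin{enumerate}[(a)]
\item The varifold $|\{x_1=|x_2|\}|$ in $\HH$ satisfies (S1) and (S2) and is smooth off the wall, but it is singular along an $(n-1)$-plane.
\item In the complement of an open disc in $\R^2$, take a curve made of an arc of the circle and the two half-lines that continue it tangentially. The product of a short arc of this kind, together with its half-lines, with $\R^{n-1}$ satisfies (S1)--(S3). It is $C^{1,1}$ but not $C^2$.
\item Half of the Simons cone, multiplied by $\R^{n-7}$, has a singular set of dimension $n-7$ in the wall.
\end{enumerate}
\end{example}

\section{Flat limits}\label{sec:flat}

\subsection{Books and the induction}
A \emph{book} with $q\ge1$ pages is a varifold $\bC=\sum_{j=1}^q|H_j|$ that is stationary in the free boundary sense in $(\HH,\delta)$, where the $H_j$ are half-hyperplanes with a common boundary in the wall. The pages $H_j$ may be repeated, and their common boundary is the \emph{spine}. After a rigid motion of $\HH$,
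\begin{equation}\label{eq:book}
H_j=\{(rp_j,y):r\ge0\},\qquad p_j=(\sin\theta_j,\cos\theta_j),\qquad \sum_{j=1}^q\cos\theta_j=0,
\end{equation}
with $0\le\theta_1\le\dots\le\theta_q\le\pi$. On the spine, $\Theta(\bC,\cdot)=q$.

The book is \emph{orthogonal} if every $\theta_j=\frac\pi2$, \emph{tangential} if every $\theta_j\in\{0,\pi\}$, and \emph{singular} otherwise. An integral cone in $(\HH,\delta)$ that is stationary in the free boundary sense, and invariant along an $(n-1)$-dimensional subspace of the wall, is a book.

\begin{proposition}\label{prop:main}
Let $V_i\in\cS(\B_4,g_i)$ with $\mu(g_i)\to0$, and suppose that $V_i$ converges to the book $\bC$ in \eqref{eq:book}.
\begin{enumerate}[\normalfont(a)]
\item $\bC$ is not singular.
\item If $\bC$ is orthogonal, then for large $i$, $V_i$ is in $\B_{1/4}$ a sum of $q$ smooth free boundary minimal graphs over $H_1$. Any two of them are equal or disjoint, and they tend to zero smoothly.
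\item If $\bC$ is tangential, then for large $i$, $V_i$ is in $\B_{1/4}$ a sum of $q/2$ graphs as in Definition \ref{def:reg}(c). They tend to zero in $C^{1,1}$.
\end{enumerate}
\end{proposition}

We prove this by induction on $q$. \emph{From now until the end of Section \ref{sec:tan}, we fix $q\ge1$ and assume Proposition \ref{prop:main} for books with fewer than $q$ pages.}

\begin{lemma}\label{lem:local}
Let $V_i$ satisfy (S1)--(S3) for $g_i$ in a fixed neighborhood of $Z$, with $g_i\to g$ smoothly and $V_i\to V$. Suppose that some tangent cone of $V$ at $Z$ is a book with fewer than $q$ pages. Then $Z$ is a regular point of $V$, and near $Z$ the convergence is as in Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
A diagonal sequence of rescalings of the $V_i$ converges to the book, so the book is not singular. By the usual contradiction argument, the graphical conclusions of (b) and (c) hold, with uniform estimates, whenever the metric and the varifold are close enough to $\delta$ and to the book. This applies to $(V_i)_{Z,\rho}$ for one small $\rho$ and all large $i$. Now pass to the limit in the ordered graphs. In the orthogonal case all limit graphs pass through $Z$, so they coincide by the Hopf lemma and the strong maximum principle.
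\end{proof}

\subsection{Reflection}
A \emph{flat limit} is a varifold in $\HH$ that is a limit of varifolds $V_i\in\cS(\Omega_i,g_i)$, where the $\Omega_i$ exhaust $\HH$ and $g_i\to\delta$ locally smoothly. Flat limits are integral and stationary in the free boundary sense, by Lemma \ref{lem:app}. By a diagonal argument, their tangent cones at wall points and at infinity are again flat limits.

\begin{lemma}\label{lem:double}
Let $V$ be a flat limit and $K=\{Z\in\partial\HH:\Theta(V,Z)\ge q\}$. Suppose that $K$ has dimension at most $n-2$ and contains no regular point of $\tilde V$. Then $\tilde V\in\cW$.
\end{lemma}

\begin{proof}
Off the wall, Theorem \ref{thm:W} applies to the approximating sequence. By Lemma \ref{lem:app}(d), at all points of $\spt\|V\|\cap\partial\HH$ outside a set of dimension at most $n-2$, some tangent cone is a book with fewer than $q$ pages. Such a point is regular for $V$ by Lemma \ref{lem:local}.

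At an orthogonal point, $\tilde V$ is smooth by reflection. At a tangential point the graphs are minimal, by Remark \ref{rmk:graph}, because the wall is flat. By the strong maximum principle, those that touch the wall lie in it. So $\tilde V$ is smooth there too. Hence the singular set of $\tilde V$ has dimension at most $n-2$, and $\tilde V$ has no classical singularity.

It remains to check stability. Lemma \ref{lem:local} applies at every regular point of $\tilde V$ in the wall. So the tangential points form entire components of the regular part of $\tilde V$, and these components are flat. Near $\Reg^*V$ the convergence is smooth up to the wall, and the sheets of $V_i$ lie in $\Reg^*V_i$.

Given a normal field with compact support in $\Reg^*V$, extend it to an ambient field tangent to the wall, and use its normal part along $V_i$ in (S2). In the limit we obtain (S2) for $V$, with no boundary term. Finally, a normal field on the remaining components of the regular part of $\tilde V$ restricts to an admissible field on each side of the wall. Adding the two inequalities gives stability.
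\end{proof}

\subsection{Flatness at all scales}
Let $\cF_q$ be the set of varifolds $V$ in $\HH$, with $\tilde V$ of density at most $q$ at infinity, that are of one of the following types:
\begin{enumerate}[(i)]
\item a book;
\item a finite sum of parallel half-hyperplanes orthogonal to the wall;
\item a finite sum of hyperplanes $\{x_1=c\}$, $c\ge0$.
\end{enumerate}
The zero varifold is included. The set $\cF_q$ is invariant under rescaling about wall points. It is compact, because books whose spines go to infinity subconverge to type (iii).

\begin{proposition}\label{prop:flat}
Let $V_i$ and $\bC$ be as in Proposition \ref{prop:main}, with $q$ pages. Then
\[
\sup\big\{\bd\big((V_i)_{Z,\rho},\cF_q\big):Z\in\partial\HH,\ |Z|\le2,\ 0<\rho\le1\big\}\to0 .
\]
In particular, if $|Z_i|\le2$ and $\rho_i\to0$, every subsequential limit of $(V_i)_{Z_i,\rho_i}$ belongs to $\cF_q$.
\end{proposition}

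\begin{proof}
We first claim that there is $\eps_0>0$ with the following property. If $V'\ne0$ is a cone in $\HH$ with $\tilde V'\in\cW$, $\Theta(V',0)\le q$ and $\bd(V',\cF_q)\le\eps_0$, then $\tilde V'$ is supported in a hyperplane.

Otherwise, a sequence of counterexamples converges to a nonzero cone whose double is in $\cW$ and which agrees in $\B_1$ with an element of $\cF_q$. This cone is a book. It is not singular, so its double is a multiple of a hyperplane. By Theorem \ref{thm:W} the doubled approximating cones are smooth at the vertex. Hence they are supported in hyperplanes, which proves the claim.

Suppose that the proposition fails. Along a subsequence there are $\eps\in(0,\eps_0]$ and points $Z_i$ such that $\bd((V_i)_{Z_i,\rho},\cF_q)\ge\eps$ for some $\rho\le1$. Let $\rho_i$ be the largest such $\rho$. Since $V_i\to\bC$, we have $\rho_i\to0$. By Lemma \ref{lem:app}, a subsequence of $(V_i)_{Z_i,\rho_i}$ converges to a flat limit $V$, and $\tilde V$ has density at most $q$ at infinity. By the choice of $\rho_i$,
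\begin{equation}\label{eq:choice}
\bd(V,\cF_q)=\eps,\qquad \bd(V_{0,R},\cF_q)\le\eps\quad\text{for all }R\ge1 .
\end{equation}

Let $K$ be as in Lemma \ref{lem:double}. If $K\neq\emptyset$, the monotonicity formula shows that $\tilde V$ is a cone about every point of $K$. Then $K$ is an affine subspace along which $V$ is invariant. By \eqref{eq:choice}, $V$ is not a book. So $\dim K\le n-2$, and no point of $K$ is regular for $\tilde V$. Whether or not $K$ is empty, Lemma \ref{lem:double} gives $\tilde V\in\cW$.

By \eqref{eq:choice} and the claim, a tangent cone of $\tilde V$ at infinity is a multiple of a hyperplane. The corresponding rescalings converge smoothly, by Theorem \ref{thm:W}. So $\tilde V$ is smooth and its second fundamental form vanishes. It is therefore a finite sum of parallel hyperplanes. By symmetry these are orthogonal or parallel to the wall. Thus $V\in\cF_q$, contrary to \eqref{eq:choice}.

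The last assertion follows by applying the first at the scales $R\rho_i$ for every $R$, and using the compactness of $\cF_q$.
\end{proof}

\section{Parametrization near a singular book}\label{sec:param}

In this section and the next, we suppose that $V_i\to\bC$ as in Proposition \ref{prop:main}, where $\bC$ is singular and has $q$ pages. We will find a boundary classical singularity of $V_i$. Constants $C$ depend only on $n$ and $\bC$. Fix an index $k$ with $0<\theta_k<\pi$, and put $p_j^\perp=(-\cos\theta_j,\sin\theta_j)$.

\begin{lemma}\label{lem:sheets}
For every small $\tau>0$ there is $\eps>0$ with the following property. Let $V\in\cS(\B_{20\rho}(Z),g)$ satisfy $\mu(g_{Z,20\rho})\le\eps$ and
\begin{equation}\label{eq:good}
\bd(V_{Z,20\rho},\bC)\le\eps .
\end{equation}
Then $\|V_{Z,\rho}\|(\B_{15})\le C$. In the region $\{\frac14<|x|<10,\ |y|<10\}$, the varifold $V_{Z,\rho}$ is the sum of $q$ graphs
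\[
\{(rp_j+w_j(r,y)p_j^\perp,\,y)\},\qquad \|w_j\|_{C^{1,1}}\le\tau,
\]
with $w_j\le w_{j+1}$ whenever $\theta_j=\theta_{j+1}$. The graphs are smooth and minimal off the wall.
\end{lemma}

\begin{proof}
Let $m_+$ and $m_-$ be the numbers of pages with $\theta_j=0$ and $\theta_j=\pi$. There is at least one other page, and each other page has $|\cos\theta_j|<1$. So \eqref{eq:book} gives $|m_+-m_-|<q-m_+-m_-$, that is, $2m_\pm<q$.

Consider any sequence converging to $\bC$. Away from the spine, Theorem \ref{thm:W} applies near the pages that leave the wall, and Proposition \ref{prop:main}(c) with $2m_\pm$ pages applies near the others. There is no support elsewhere, by Lemma \ref{lem:app}(c). The local graphs are ordered, so they fit together. The lemma follows by contradiction.
\end{proof}

The number $\tau$ will be fixed in Lemma \ref{lem:decay}, and $\eps$ is then fixed as well. Write $V=V_i$ and $\mu=\mu(g_i)$, with $i$ large. We call $(Z,\rho)$ \emph{good} if \eqref{eq:good} holds. Its $j$-th \emph{sheet} is the $j$-th graph, scaled back. By Remark \ref{rmk:graph}, the sheets have mean curvature at most $C\mu$.

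Suppose that two good pairs have radii within a factor $8$ of each other, and that the $x_2$-coordinates of their centers differ by at most $C\tau$ times the radius. Then, for small $\tau$, their $j$-th sheets agree where both are defined. Indeed, both lists enumerate in order the graphs that make up $V$ near the same page. We call this the \emph{consistency of labels}.

Put $r_0=\frac1{100}$. For $0<\beta\le r_0/2$, define
\[
b_\beta(y)=\beta+\big(|y|-\tfrac14\big)_+^2,\qquad \Omega_\beta=\{(r,y):b_\beta(y)\le r\le r_0\}.
\]
The set $\Omega_\beta$ is compact and convex, and it grows as $\beta$ decreases. We have
\begin{equation}\label{eq:b}
b_\beta(y)\le 2b_\beta(y_0)+2|y-y_0|^2 .
\end{equation}

Fix $\kappa>0$. As in Lemma \ref{lem:sheets}, for large $i$ the varifold $V_i$ is a sum of $q$ ordered graphs over $\bC$ in $\B_1\cap\{|x|>\kappa/10\}$, and these graphs tend to zero. Write the $k$-th graph as $\{(rp_k+u_i^*(r,y)e_2,y)\}$. This is possible because $\sin\theta_k>0$. On $\{\kappa\le r\le r_0,\ |y|\le\frac12\}$, the function $u_i^*$ tends to zero in $C^1$.

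\begin{definition}
A \emph{center function} on $\Omega_\beta$ is a continuous function $u$, equal to $u_i^*$ on $\{r=r_0\}$, with the following property. For each $(r,y)\in\Omega_\beta$, put $Z(r,y)=(0,u(r,y),y)$. Then the pair $(Z(r,y),r)$ is good, and $Z(r,y)+(rp_k,0)$ lies on its $k$-th sheet.
\end{definition}

Given a center function, let $v_j(r,y)=r\,w_j(1,0)$, where the $w_j$ belong to the pair $(Z(r,y),r)$. Thus $v_k=0$. We set
\begin{equation}\label{eq:X}
U=\big(u,(v_j)_{j\ne k}\big),\qquad X_j(r,y)=\big(rp_j+u(r,y)e_2+v_j(r,y)p_j^\perp,\ y\big).
\end{equation}

\begin{lemma}\label{lem:param}
There is at most one center function on $\Omega_\beta$. If it exists, the following hold.
\begin{enumerate}[\normalfont(a)]
\item $u$ is smooth, each $v_j$ is locally $C^{1,1}$, $|DU|\le C\tau$, and $|v_j|\le\tau r$. Each $X_j$ parametrizes a hypersurface with mean curvature at most $C\mu$, and $\sum_j|X_j(\Omega_\beta)|\le V$.
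\item Let $0<b\le r_0/8$ and $\xi(x,y)=|x-u(b,y)e_2|/b$. Over the set $\{y:b_\beta(y)\le b\}$, we have $V=\sum_j|X_j(\Omega_\beta)|$ in $\{\frac32<\xi<6\}$. Over any ball of radius $b$ in that set, the part of $V$ in $\{\xi\le\frac32\}$ has mass at most $Cb^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(r,y)$, let $(r',y')$ be close to it, and put $\hat u=u(r',y')-u(r,y)$. By consistency of labels, $X_j(r',y')$ lies on the $j$-th sheet of $(Z(r,y),r)$. This means that
\begin{equation}\label{eq:implicit}
v_j(r',y')+\hat u\sin\theta_j=r\,w_j\Big(\frac{r'+\hat u\cos\theta_j}{r},\frac{y'-y}{r}\Big).
\end{equation}

For $j=k$, this is a nondegenerate implicit equation for $\hat u$. It shows that $u$ is smooth, that $|Du|\le C\tau$, and that $u$ is locally determined by its value at one point. Uniqueness follows, since $\Omega_\beta$ is connected. For $j\ne k$, equation \eqref{eq:implicit} gives the claims about $v_j$.

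By convexity, $u$ is $C\tau$-Lipschitz. So consistency of labels applies to any two of our pairs with comparable radii. If two of the maps $X_j$ pass through the same point, their parameters $r$ agree up to a factor $1+O(\tau)$. They then parametrize sheets of one good pair, with different indices. This proves (a).

For $r\ge b$ we have $\xi(X_j(r,y))=(1+O(\tau))r/b$, and for $r\le b$ we have $\xi(X_j(r,y))\le1+C\tau$. For $b\le r\le7b$, the point $X_j(r,y)$ runs along the slice at $y$ of the $j$-th sheet of $(Z(b,y),b)$. Now (b) follows from Lemma \ref{lem:sheets} for this pair.
\end{proof}

We extend $U$ to the \emph{core} $\{0\le r<b_\beta(y)\}$ by
\[
u(r,y)=u(b_\beta(y),y),\qquad v_j(r,y)=\frac{r}{b_\beta(y)}\,v_j(b_\beta(y),y).
\]
The extension satisfies $|DU|\le C\tau$, and $v_j=0$ on $\{r=0\}$. The extended maps $X_j$ take values in $\HH$ and have a common boundary in the wall. We do not claim that they describe $V$ in the core.

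\section{Improvement of excess}\label{sec:excess}

Fix a center function on $\Omega_\beta$, and a point $y_0$ with $b_0:=b_\beta(y_0)\le r_0/4$. For $R\le R_0:=r_0/10$, put
\[
Q_R=\{(r,y):r>0,\ r^2+|y-y_0|^2<R^2\},\qquad \|f\|_R=\Big(\fint_{Q_R}|f|^2\Big)^{1/2},
\]
and $e(R)=(b_0/R)^{1/2}+R^{1/2}$. Let $\mathcal T_R$ be the space of maps $\Phi=(\phi,(\chi_j)_{j\ne k})$ in $W^{1,2}(Q_R)$ that vanish on the curved part of $\partial Q_R$, and whose components $\chi_j$ also vanish on $\{r=0\}$. We put $\chi_k=0$.

Let $F(DU)$ be the sum of the area elements of the maps $X_j$, computed in the constant metric $g(X_k(0,y_0))$. It is a smooth function of $DU$ near $0$. To compute its Hessian, put $t=u\cos\theta_j$ and $w=v_j+u\sin\theta_j$. The Euclidean area element of $X_j$ is
\[
\Big((1+t_r)^2+w_r^2+|(1+t_r)D_yw-w_rD_yt|^2\Big)^{1/2}=1+t_r+\tfrac12|Dw|^2+O(|DU|^3).
\]
The linear terms cancel in the sum over $j$, by \eqref{eq:book}. The quadratic form
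\[
\mathbb A\,DU\cdot DU=\sum_{j=1}^q|Dv_j+\sin\theta_j\,Du|^2
\]
is positive definite, since $v_k=0$ and $\sin\theta_k>0$. We conclude that
\begin{equation}\label{eq:hess}
|D^2F(P)-\mathbb A|\le C(\tau+\mu)\qquad\text{for }|P|\le C\tau .
\end{equation}

The first step is to show that $U$ almost solves the Euler--Lagrange system of $F$.

\begin{lemma}\label{lem:EL}
For $R\le R_0$ and $\Phi\in\mathcal T_R$,
\[
\Big|\fint_{Q_R}DF(DU)\cdot D\Phi\Big|\le Ce(R)\|D\Phi\|_R .
\]
\end{lemma}

\begin{proof}
Put $b=2b_0+8R^2$. If $b>R/10$, the estimate is trivial because $DF(DU)$ is bounded. So assume $b\le R/10$. By \eqref{eq:b}, $b_\beta(y)\le b$ for $|y-y_0|\le2R$. We may assume that $\Phi$ is Lipschitz, and we extend it by zero.

For an $\R^2$-valued function $\varphi(r,y)$, let $J_j(\varphi)$ be the first variation of the $g$-area of the extended map $X_j$ in the direction $(\varphi,0)$. Its integrand is bounded by $C(|D\varphi|+\mu|\varphi|)$. Put $\varphi_j=\phi e_2+\chi_jp_j^\perp$. Freezing the metric and using the Poincar\'e inequality, we get
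\begin{equation}\label{eq:freeze}
\Big|\sum_jJ_j(\varphi_j)-\int DF(DU)\cdot D\Phi\Big|\le C\mu\int\big(R|D\Phi|+|\Phi|\big)\le CR\int|D\Phi| .
\end{equation}

Let $\bar\phi(y)$ be obtained by averaging $\phi$ over $r\in(0,b)$ and then mollifying in $y$ at scale $b$. Standard estimates give
\begin{equation}\label{eq:moll}
b\int\sup_{|y'-y|\le b}|D\bar\phi(y')|\,dy+\frac1b\int_{\{r<5b\}}\Big(|\phi-\bar\phi|+\sum_j|\chi_j|\Big)\le C\int_{\{r<5b\}}|D\Phi| ,
\end{equation}
and $b\int\sup_{|y'-y|\le b}|\bar\phi(y')|\,dy\le C\int|\phi|$.

Let $\zeta$ be a cut-off function equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. Take $\xi$ from Lemma \ref{lem:param}(b), and put $\zeta_j=\zeta(\xi\circ X_j)$. Then $\zeta_j=1$ for $r\le\frac32b$, $\zeta_j=0$ for $r\ge5b$, and $|D\zeta_j|\le C/b$. We split
\[
\varphi_j=(1-\zeta_j)\varphi_j+\zeta_j(\varphi_j-\bar\phi e_2)+\zeta_j\bar\phi e_2 .
\]

The first term is supported in $\{r>b\}$, where $X_j$ has mean curvature at most $C\mu$. It contributes at most $C\mu\int|\Phi|$. By \eqref{eq:moll}, the second term contributes at most $C\int_{\{r<5b\}}|D\Phi|+C\mu\int|\Phi|$.

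The third term is the restriction to $X_j$ of the ambient field $Y=\zeta(\xi)\bar\phi(y)e_2$. This field is tangent to the wall, so the first variation of $V$ vanishes on it. By Lemma \ref{lem:param}(b), $V$ and the sum of the extended surfaces agree in $\{\frac32<\xi<6\}$. In $\{\xi\le\frac32\}$ we have $Y=\bar\phi(y)e_2$, and both varifolds have mass at most $Cb^n$ over each ball of radius $b$. Hence
\[
\Big|\sum_jJ_j(\zeta_j\bar\phi e_2)\Big|\le Cb\int\sup_{|y'-y|\le b}\big(|D\bar\phi|+\mu|\bar\phi|\big)(y')\,dy .
\]

Together with \eqref{eq:freeze} and \eqref{eq:moll}, these estimates give
\[
\Big|\int DF(DU)\cdot D\Phi\Big|\le C\int_{\{r<5b\}}|D\Phi|+CR\int|D\Phi| .
\]
The lemma follows from the Cauchy--Schwarz inequality, since $(b/R)^{1/2}\le Ce(R)$.
\end{proof}

Let $\mathcal P$ be the space of gradients of linear maps $(u,(v_j)_{j\neq k})$ whose components $v_j$ vanish on $\{r=0\}$. We define the \emph{excess}
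\[
\mathcal E(R)=\min_{P\in\mathcal P}\|DU-P\|_R ,
\]
and write $P_R$ for the minimizer. Note that $|P_R|\le\|DU\|_R\le C\tau$.

\begin{lemma}\label{lem:decay}
There is $\lambda\in(0,\frac14)$, depending only on $n$ and $\bC$, such that if $\tau$ and $\mu$ are small enough, then
\[
\mathcal E(\lambda R)\le\lambda^{3/4}\mathcal E(R)+Ce(R)\qquad\text{for all }R\le R_0 .
\]
\end{lemma}

\begin{proof}
We use Campanato's comparison method \cite{Gia}. Let $\ell$ be the linear map with gradient $P_R$. By the Lax--Milgram theorem, there is $W$ with $\Psi:=U-\ell-W\in\mathcal T_R$ and
\[
\int_{Q_R}\big(\mathbb A\,DW+DF(P_R)\big)\cdot D\Phi=0\qquad\text{for all }\Phi\in\mathcal T_R .
\]
Taking $\Phi=\Psi$, we find
\begin{align*}
\fint_{Q_R}\mathbb A\,D\Psi\cdot D\Psi={}&\fint_{Q_R}\big(\mathbb A(DU-P_R)+DF(P_R)-DF(DU)\big)\cdot D\Psi\\
&+\fint_{Q_R}DF(DU)\cdot D\Psi .
\end{align*}
By \eqref{eq:hess} and Lemma \ref{lem:EL},
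\[
\|D\Psi\|_R\le C(\tau+\mu)\mathcal E(R)+Ce(R).
\]

The map $W$ solves a strongly elliptic system with constant coefficients. On $\{r=0\}$, its components $v_j$ vanish and its component $u$ satisfies a natural boundary condition with constant data. So the $y$-derivatives of $W$ solve the homogeneous problem. They are controlled by the Caccioppoli inequality, and the system controls the remaining derivatives. Thus
\[
R\sup_{Q_{R/2}}|D^2W|\le C\|DW\|_R\le C\big(\mathcal E(R)+\|D\Psi\|_R\big).
\]

Since $P_R+DW(0,y_0)\in\mathcal P$, we obtain
\[
\mathcal E(\lambda R)\le C\lambda\,\mathcal E(R)+C\lambda^{-n/2}\big((\tau+\mu)\mathcal E(R)+e(R)\big).
\]
Choose first $\lambda$, and then $\tau$ and $\mu$, small enough.
\end{proof}

We iterate Lemma \ref{lem:decay}. For $R\le R_1\le R_0$, this gives
\begin{equation}\label{eq:iter}
\mathcal E(R)\le C\Big((R/R_1)^{3/4}\mathcal E(R_1)+R^{1/2}+(b_0/R)^{1/2}\Big).
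\end{equation}
We also have $|P_{\lambda R}-P_R|\le C\mathcal E(R)$. Summing the three geometric series in \eqref{eq:iter} over the scales between $R$ and $R_1$, we obtain
\begin{equation}\label{eq:drift}
\|DU\|_R\le C\Big(\|DU\|_{R_1}+R_1^{1/2}+(b_0/R)^{1/2}\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:main}(a)]
Let $I_i$ be the set of $\beta\in(0,r_0/2]$ for which $V_i$ has a center function on $\Omega_\beta$, with strict inequality in \eqref{eq:good} for all its pairs. Put $\beta_i=\inf I_i$. The functions $u_i^*$ show that each fixed $\beta$ belongs to $I_i$ for large $i$.

If $\beta\in I_i$, then all larger values belong to $I_i$. By \eqref{eq:implicit}, the implicit function theorem and the compactness of $\Omega_\beta$, so do slightly smaller values.

\emph{Step 1: $\beta_i=0$ for large $i$.} Suppose that $\beta_i>0$ along a subsequence. The center functions for $\beta>\beta_i$ are consistent and uniformly Lipschitz. So they extend to a center function $u_i$ on $\Omega_{\beta_i}$. Since $\beta_i\notin I_i$, there is a point $(b_i,y_i)$ such that, with $Z_i=(0,u_i(b_i,y_i),y_i)$,
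\begin{equation}\label{eq:fail}
\bd\big((V_i)_{Z_i,20b_i},\bC\big)=\eps .
\end{equation}
This point lies in no $\Omega_\beta$ with $\beta>\beta_i$, so $b_i=b_{\beta_i}(y_i)$.

Fix $\kappa>0$. By uniqueness, $u_i=u_i^*$ on $\Omega_{\beta_i}\cap\{r\ge\kappa\}$ for large $i$. On this set, both $DU_i$ and the distance in \eqref{eq:good} tend to zero uniformly. Hence $b_i\to0$.

Take $y_0=y_i$ and $b_0=b_i$ in \eqref{eq:drift}, and fix $R_1$. By \eqref{eq:b}, $DU_i\to0$ uniformly on $Q_{R_1}\cap\{r\ge3R_1^2\}$. Since $DU_i$ is bounded, $\limsup_i\|DU_i\|_{R_1}\le CR_1^{1/2}$. We take $R=Lb_i$ in \eqref{eq:drift}, and let $i\to\infty$ and then $R_1\to0$. This gives
\begin{equation}\label{eq:L}
\limsup_{i\to\infty}\|DU_i\|_{Lb_i}\le CL^{-1/2}\qquad\text{for every }L\ge1 .
\end{equation}

Now rescale about $Z_i$ by the factor $b_i$. By Proposition \ref{prop:flat}, a subsequence of $(V_i)_{Z_i,b_i}$ converges to some $V'\in\cF_q$. The rescaled maps converge locally uniformly to maps $X_j'$ of the form \eqref{eq:X}. These are given by a Lipschitz map $U'$ on $\{r\ge0\}$, with $u'(1,0)=0$.

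The rescaled core radius $b_i^{-1}b_{\beta_i}(y_i+b_iy)$ tends to $1$ locally uniformly, because $(|y_i|-\frac14)_+\le b_i^{1/2}$. On $\{r>1\}$ the convergence of the maps is locally $C^1$, by Lemma \ref{lem:sheets}. So Lemma \ref{lem:param}(a) gives
\[
V'\ge\sum_j|X_j'(\{r>1\})| .
\]

By \eqref{eq:L}, the mean of $|DU'|^2$ over the half-ball of radius $L$ is at most $C/L$. Hence the tangent cone of $V'$ at infinity is at least $\bC$. Its double has density at most $q$, so it equals $\bC$. An element of $\cF_q$ with this tangent cone at infinity is a translate $\bC+se_2$.

The connected set $X_k'(\{r\ge1\})$ lies in one page of $V'$, and it is asymptotic to $H_k$. So $u'\equiv s$ on $\{r\ge1\}$, and therefore $s=0$. Thus $V'=\bC$, which contradicts \eqref{eq:fail}.

\emph{Step 2: the junction.} Fix a large $i$, so that $\beta_i=0$. Then $U$ is defined and Lipschitz on $\{0<r\le r_0,\ |y|\le\frac14\}$, and it extends to $r=0$ with $v_j=0$ there. For $|y_0|\le\frac18$, let $\beta\to0$ in \eqref{eq:iter}. We get $\mathcal E(R)\le CR^{1/2}$.

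The proofs of Lemmas \ref{lem:EL} and \ref{lem:decay} also apply in balls contained in $\{r>0\}$. There, all constant matrices are allowed and there is no core. They give the interior version of \eqref{eq:iter}. By Campanato's criterion, $U$ is $C^{1,1/2}$ up to $\{r=0\}$ near the origin.

The maps $X_j$ are therefore $C^{1,1/2}$ embeddings with the common boundary $\Gamma=\{(0,u(0,y),y)\}$. By Lemma \ref{lem:param}(b), used for all small $b$, their sum equals $V_i$ near $X_k(0,0)$ and off $\Gamma$. Moreover, $\|V_i\|(\Gamma)=0$. The support is smooth off the wall, because ordered minimal graphs that touch coincide locally.

The tangent half-spaces of the $X_j$ are within $C\tau$ of the pages of $\bC$. For small $\tau$, they are neither all orthogonal nor all tangent to the wall. So $X_k(0,0)$ is a boundary classical singularity of $V_i$, contrary to (S3).
\end{proof}

\section{Orthogonal case}\label{sec:orth}

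We now know that no flat limit is a singular book with at most $q$ pages. Let $V_i\to\bC$ as in Proposition \ref{prop:main}, where $\bC$ has $q$ pages and is orthogonal or tangential. The first lemma applies to both cases.

\begin{lemma}\label{lem:type}
For large $i$, the following hold.
\begin{enumerate}[\normalfont(a)]
\item The set $M^i=\spt\|V_i\|\cap\B_1\cap\{x_1>0\}$ is a smooth embedded hypersurface.
\item If $\bC$ is orthogonal, then $\|V_i\|(\B_1\cap\partial\HH)=0$, and $|\nabla x_1|\to1$ uniformly on $M^i$. If $\bC$ is tangential, then $|\nabla x_1|\to0$ uniformly on $M^i$.
\item Fix $i$, and let $V'$ be a limit of $(V_i)_{Z_l,\rho_l}$, where $Z_l\to Z\in\B_1$ and $\rho_l\to0$. Then neither $V'$ nor any of its tangent cones at wall points is a singular book.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cF^\perp$ and $\cF^\parallel$ be the sets of elements of $\cF_q$ of types (ii) and (iii), respectively, whose supports meet $\overline{\B}_{1/2}$. These sets are compact, and they are at positive $\bd$-distance from each other.

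Suppose that $|Z|\le2$, $\rho\le1$, and $\spt\|V_i\|$ meets $\overline{\B}_{\rho/2}(Z)$. By Proposition \ref{prop:flat} and Proposition \ref{prop:main}(a), $(V_i)_{Z,\rho}$ is within $o(1)$ of $\cF^\perp\cup\cF^\parallel$, uniformly in $Z$ and $\rho$. The condition on the support persists as $\rho$ increases to $1$. By continuity in $\rho$, $(V_i)_{Z,\rho}$ is within $o(1)$ of $\cF^\perp$ if $\bC$ is orthogonal, and of $\cF^\parallel$ if $\bC$ is tangential.

For $X\in M^i$ with $x_1\le\frac12$, use this with $Z=(0,x_2,y)$ and $\rho=2x_1$, and apply Theorem \ref{thm:W}. For $x_1>\frac12$, apply Theorem \ref{thm:W} directly. This gives (a) and the statements about $\nabla x_1$.

If $\|V_i\|(\B_1\cap\partial\HH)>0$, then at some point a tangent cone of $V_i$ is a positive integer multiple of the wall. This is impossible if all small rescalings there are close to $\cF^\perp$. So (b) holds.

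In (c), $V'$ and its tangent cones are flat limits. By Lemma \ref{lem:app}(a), their doubles have density less than $q+1$ when $i$ is large. So a book among them has at most $q$ pages, and it is not singular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(b)]
Here $\bC=q|H|$, where $H=\HH\cap\{x_2=0\}$. Fix a large $i$, and write $V=V_i$ and $M=M^i$.

\emph{Step 1: separation of the sheets.} By Theorem \ref{thm:W}, near $\{x_1=\frac14\}\cap\B_{3/4}$ the varifold $V$ is a sum of graphs $G_1,\dots,G_q$ over $H$. Any two of them are equal or disjoint. By Lemma \ref{lem:type}, the vector field $\nabla x_1/|\nabla x_1|^2$ on $M$ is close to $e_1$. So its trajectory through any point of $M\cap\B_{1/2}$ reaches $\{x_1=\frac14\}$ inside $\B_{3/4}$.

Let $M_j$ be the set of points of $M\cap\B_{1/2}$ whose trajectory meets $G_j$. It is open and closed in $M\cap\B_{1/2}$. The multiplicity of $V$ is constant along trajectories, and $V$ has no mass on the wall. Therefore
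\[
V=\sum_{j=1}^q|M_j|\qquad\text{in }\B_{1/2}.
\]
Any two of the $M_j$ are equal or disjoint, and each is stationary off the wall. As $i\to\infty$, every limit of $|M_j|$ is a constant multiple of $|H|$, by the constancy theorem. Looking near $\frac14e_1$, we see that $|M_j|\to|H|$.

\emph{Step 2: each sheet is stationary in the free boundary sense.} Put $W=|M_j|$, and let $\sigma$ be its boundary measure from Lemma \ref{lem:app}(b). It satisfies $\sigma(B_\rho(Z))\le C\rho^{n-1}$ locally, so it vanishes on $\Ha^{n-1}$-null sets. We have $|\nabla x_1|\ge\frac12$ on $M_j$. So letting $s\to0$ in \eqref{eq:flux} gives $|\delta W(\varphi)|\le2\int|\varphi|_g\,d\sigma$ for every vector field $\varphi$. Hence
\[
\delta W(\varphi)=\int\langle\varphi,f\rangle_g\,d\sigma
\]
for a bounded vector field $f$.

By Lemma \ref{lem:app}(d), $\sigma$-almost every $Z$ is a Lebesgue point of $f$, lies in $\overline{M_j}$, and has a tangent cone of $V$ that is a book. By Lemma \ref{lem:type}(b) and (c), this book is a multiple of an orthogonal half-hyperplane $H'$.

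Along a subsequence of the same scales, the rescalings of $W$ converge to $m|H'|$ for some $m\ge0$, again by the constancy theorem. The trajectories that start at points of $M_j$ near $Z$ stay in $M_j$ and rise almost vertically. So the rescalings contain points at height $1$ and at bounded distance from the origin. The interior monotonicity formula gives $m>0$.

The first variations converge. Thus the rescalings of $\sigma$ converge to $m\Ha^{n-1}\llcorner\partial H'$, and those of $f\sigma$ converge to $-e_1\,m\Ha^{n-1}\llcorner\partial H'$. Since $Z$ is a Lebesgue point, $f(Z)=-e_1$. So $\delta W$ vanishes on vector fields tangent to the wall.

\emph{Step 3: conclusion.} Theorem \ref{thm:GJ} now applies to each $|M_j|$. Distinct graphs are disjoint off the wall. They both meet the wall orthogonally, so by the Hopf lemma they are disjoint on the wall as well.
\end{proof}

\section{Tangential case}\label{sec:tan}

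\begin{proof}[Proof of Proposition \ref{prop:main}(c)]
Here $q=2m$ and $\bC=m|\partial\HH|$. Fix a large $i$, and write $V=V_i$, $M=M^i$, $\mu=\mu(g_i)$ and $z=(x_2,y)$. We work over the ball $B^n_{7/8}$ in the wall. By Lemma \ref{lem:type}, $M$ is smooth and almost parallel to the wall. It also lies in $\{x_1\le o(1)\}$.

Let $f_l(z)$ be the height of the $l$-th highest point of $M$ above $z$, counted with multiplicity. Put $f_l(z)=0$ if there are fewer than $l$ such points. Over a small neighborhood of any $z$, the part of $M$ above a height $s>0$ is contained in finitely many disjoint graphs with small gradient. So $\max\{f_l,s\}$ has Lipschitz constant $o(1)$ for every $s>0$, and the same is true of $f_l$. Where $f_l>0$, its graph is smooth and minimal. Moreover,
\begin{equation}\label{eq:sum}
V\llcorner\{x_1>0\}=\sum_{l\ge1}|\graph f_l\cap\{x_1>0\}| .
\end{equation}
We fix $l$ and write $f=f_l$.

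\emph{Step 1: $Df$ tends to zero at the zero set.} Let $z_0$ be a boundary point of $\{f>0\}$ in $B^n_{7/8}$, and normalize so that $g=\delta$ there. Let $a$ be the upper limit of $|Df(z)|$ as $z\to z_0$ with $f(z)>0$. Suppose that $a>0$.

Choose $z_h\to z_0$ with $|Df(z_h)|\to a$, and rescale about $(0,z_h)$ by the factor $f(z_h)$. Along a subsequence, $V$ converges to a varifold $V'$, and $f$ converges to a Lipschitz function $f'$ on $\R^n$ with $f'(0)=1$. On $\{f'>0\}$ the convergence is smooth and $f'$ solves the Euclidean minimal surface equation. There, $|Df'|\le a=|Df'(0)|$.

Put $e=Df'(0)/a$. The derivative $D_ef'$ solves a linear elliptic equation with no zero order term, and it attains its maximum at $0$. So $Df'=ae$ on the component of $\{f'>0\}$ that contains $0$. That component is then the half-space $\{1+a\,e\cdot z>0\}$.

Thus $\spt\|V'\|$ contains a half-hyperplane of slope $a$ with boundary in the wall. By Lemma \ref{lem:app}(d), at some point of this boundary a tangent cone of $V'$ is a book. This book has a page of slope $a$, so it is singular. This contradicts Lemma \ref{lem:type}(c). Hence $a=0$, and
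\begin{equation}\label{eq:littleo}
f(z)=o(|z-z_0|)\qquad\text{at every zero }z_0\text{ of }f .
\end{equation}

\emph{Step 2: the $C^{1,1}$ estimate.} We argue as in the obstacle problem \cite{Caf}, with \eqref{eq:littleo} in place of the variational inequality. On $\{f>0\}$, the minimal surface equation takes the form $|\mathcal Lf|\le C\mu$, where $\mathcal L=\sum a_{\beta\gamma}D_{\beta\gamma}$ and $(a_{\beta\gamma})$ is close to the identity.

Let $z_1\in B^n_{3/4}$ with $f(z_1)>0$, and let $d$ be the distance from $z_1$ to $\{f=0\}$. Suppose first that $d<\frac1{16}$. The Harnack inequality \cite{GT} gives
\begin{equation}\label{eq:harnack}
\sup_{B_{d/2}(z_1)}f\le C\Big(\inf_{B_{d/2}(z_1)}f+\mu d^2\Big).
\end{equation}

We claim that $f(z_1)\le C'\mu d^2$ for a large constant $C'$. If not, put
\[
\psi(z)=c\,f(z_1)\big(e^{-\Lambda|z-z_1|^2/d^2}-e^{-\Lambda}\big),
\]
with $\Lambda$ large and $c$ small, both depending only on $n$. By \eqref{eq:harnack}, $\psi\le f$ on the boundary of the annulus $\{d/2<|z-z_1|<d\}$. Inside the annulus, $\mathcal L\psi\ge c'f(z_1)/d^2\ge\mathcal Lf$. So $f\ge\psi$ there. This contradicts \eqref{eq:littleo} at a zero of $f$ nearest to $z_1$, and proves the claim.

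The claim, \eqref{eq:harnack} and interior estimates give $|D^2f(z_1)|\le C\mu$. If instead $d\ge\frac1{16}$, interior estimates give $|D^2f(z_1)|\le C(\sup f+\mu)$. By Step 1, $Df$ extends continuously by zero to $\{f=0\}$. Hence, uniformly in $l$,
\[
\|f_l\|_{C^{1,1}(B^n_{3/4})}\le C\big(\sup f_1+\mu\big)=o(1).
\]

\emph{Step 3: counting the sheets.} By Remark \ref{rmk:graph}, both $|\graph f_l|$ and the wall are stationary in the free boundary sense. They share the part over $\{f_l=0\}$. So $|\graph f_l\cap\{x_1>0\}|$ and $|\{0\}\times\{f_l>0\}|$ have the same first variation on fields tangent to the wall. By \eqref{eq:sum}, the varifold
\[
V\llcorner\partial\HH+\sum_{l\ge1}|\{0\}\times\{f_l>0\}|
\]
has finite mass over $B^n_{3/4}$ and is stationary within the wall. By the constancy theorem, it has a constant integer multiplicity $m'$.

So the multiplicity of $V$ at almost every wall point $z$ is $m'-\#\{l:f_l(z)>0\}$. It follows that $f_l\equiv0$ for $l>m'$, and that $V=\sum_{l=1}^{m'}|\graph f_l|$ over $B^n_{3/4}$. Convergence of mass gives $m'=m$. We take $u_l=f_{m+1-l}$.
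\end{proof}

This completes the induction. Proposition \ref{prop:main} holds for every $q$, and so do Lemmas \ref{lem:local} and \ref{lem:double}.

\section{Proof of Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Near $\partial N$ we use Fermi coordinates for $g_i$. They converge smoothly to Fermi coordinates for $g$. By Lemma \ref{lem:app}(c), a subsequence of the $V_i$ converges to an integral varifold $V$ that satisfies (S1). In the interior, everything follows from Theorem \ref{thm:W}.

Let $Z\in\spt\|V\|\cap\partial N$. Every tangent cone $V'$ of $V$ at $Z$ is a flat limit. Apply Lemma \ref{lem:double} with $q>\Theta(V,Z)$, so that $K$ is empty. We get $\tilde V'\in\cW$. If some $V'$ is a book, Lemma \ref{lem:local} shows that $Z$ is regular and gives the asserted convergence. Conversely, the tangent cone at a regular boundary point is a book.

If $Z$ is singular, then no $\tilde V'$ is supported in a hyperplane. So every subspace along which $V'$ is invariant consists of singular points of $\tilde V'$. By Theorem \ref{thm:W}, this is impossible if $n\le6$. If $n\ge7$, such a subspace has dimension at most $n-7$. Lemma \ref{lem:app}(d) then gives $\dim(\Sing V\cap\partial N)\le n-7$.

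In particular, $\Ha^{n-1}(\Sing V)=0$. Near a classical singularity of either kind, all points of the common boundary are singular. So $V$ satisfies (S3). The convergence is smooth near $\Reg^*V$, so (S2) passes to the limit as in the proof of Lemma \ref{lem:double}. Hence $V\in\cS(N,g)$.

Finally, let $n=7$, and suppose that singular points $X_l\ne Z$ converge to $Z\in\partial N$. Rescale about $Z$ by the factor $|X_l-Z|$. Along a subsequence we obtain a tangent cone $V'$, and the rescaled points converge to a point $X'$ with $|X'|=1$. The cone $\tilde V'\in\cW$ has discrete singular set, so it is smooth at $X'$. By Theorem \ref{thm:W} or Lemma \ref{lem:local}, applied to the rescalings of $V$, the point $X_l$ is regular for large $l$. This is a contradiction, so $\Sing V$ is discrete.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:reg} and \ref{thm:cpt}]
Theorem \ref{thm:cpt} is Theorem \ref{thm:main} with a fixed metric. For Theorem \ref{thm:reg}, take a constant sequence.
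\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
Theorem \ref{thm:reg} shows that (a) implies (c), and clearly (c) implies (b). A classical singularity lies on an $(n-1)$-dimensional manifold of singular points, so (b) implies (a).

For the last statement, we only need to consider a tangential point. By the hypothesis and Remark \ref{rmk:graph}, each graph has zero mean curvature almost everywhere. So each graph is smooth and minimal. Those that pass through the point coincide nearby, by the strong maximum principle.
\end{proof}

\appendix

\section{Free boundary varifolds under almost Euclidean metrics}\label{sec:app}

The following facts are standard; see \cite{GJ1,DM} and \cite[Section 3 and Appendix A]{Wang}. We indicate the proofs in the form used above.

\begin{lemma}\label{lem:app}
Let $g$ be a metric on $\B_4$ with $\mu=\mu(g)$ small. Let $V$ be integral and stationary in the free boundary sense. All balls below are centered on the wall and contained in $B_4$.
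\begin{enumerate}[\normalfont(a)]
\item For $\rho\le\rho'$,
\[
\rho^{-n}\|V\|(\B_\rho(Z))\le(1+C\mu)(\rho')^{-n}\|V\|(\B_{\rho'}(Z)).
\]
The density $\Theta(V,\cdot)$ exists and is upper semicontinuous on the wall. Tangent cones at wall points exist, and they are cones that are stationary in the free boundary sense.
\item Let $W$ be an integral varifold of locally finite mass that is stationary off the wall and has no mass on the wall. For $s>0$ and every $C^1_c$ vector field $\varphi$,
\begin{equation}\label{eq:flux}
\int\min\{x_1/s,1\}\dv_W\varphi\,d\|W\|=-\frac1s\int_{\{x_1<s\}}\langle\varphi,\nabla x_1\rangle_g\,d\|W\| ,
\end{equation}
where the weight is taken with respect to $g$. As $s\to0$, the measures $s^{-1}|\nabla x_1|^2\|W\|\llcorner\{x_1<s\}$ converge to a measure $\sigma$ on the wall. It satisfies
\[
\sigma(\phi)=-\delta W(\phi e_1),\qquad \sigma(B_\rho(Z))\le C\rho^{-1}\|W\|(\B_{2\rho}(Z)).
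\]
\item Consider a sequence of varifolds like $V$, with locally bounded mass and smoothly convergent metrics. A subsequence converges to an integral varifold that is stationary in the free boundary sense, and the supports converge locally in Hausdorff distance.
\item Let $0\le d\le n-1$. The set of points of $\spt\|V\|\cap\partial\HH$ at which no tangent cone is invariant along a $(d+1)$-dimensional subspace of the wall has Hausdorff dimension at most $d$. In particular, outside a set of dimension at most $n-2$, some tangent cone is a book.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), normalize so that $g(Z)=\delta$. The radial fields $\zeta(|X-Z|)(X-Z)$ are tangent to the wall. The usual proof of the monotonicity formula applies, with errors of relative size $C\mu|X-Z|$.

For (b), test the first variation with $\min\{(x_1-t)_+/s,1\}\varphi$, and let $t\to0$. This gives \eqref{eq:flux}. Then take $\varphi=\phi e_1$, and note that $\langle e_1,\nabla x_1\rangle_g=|\nabla x_1|^2$.

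For (c), apply (b) to $V\llcorner\{x_1>0\}$. The first variation of $V\llcorner\partial\HH$ on $\phi e_1$ is at most $C\mu\int|\phi|\,d\|V\|$. So the total first variation of $V$ is locally bounded in terms of its mass, and Allard's compactness theorem applies. Convergence of supports follows from a lower mass bound. At a support point off the wall, use the interior monotonicity formula up to the distance to the wall, and then use (a). On the wall, use (a) at points where the multiplicity is at least one.

Part (d) is the Almgren--Federer stratification \cite{Whi}, applied to the function $\Theta(V,\cdot)$ on the wall.
\end{proof}

\end{document}
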